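\documentclass[11pt]{article}

\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}

\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\QIP}{\mathrm{QIP}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{\Large\bf An Oracle Separating Two-Message from Three-Message\\
Quantum Interactive Proofs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper compares two-message and three-message quantum interactive proof
systems relative to oracles.
Every quantum interactive proof system can be reduced to three messages by a
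black-box transformation, and Liu has recently used arithmetization to show
that two messages also suffice.
It is proved that no black-box transformation reaches two messages: there is a
classical oracle relative to which $\QIP(2)\neq\QIP(3)$, and in fact
$\mathrm{IP}\not\subseteq\QIP(2)$.
Classical Arthur-Merlin games with any unbounded number of messages already
give the separation, which is best possible.
The underlying query lower bound is tight up to a constant in the exponent.
The main tool is entropic regularization, which resembles the Marriott-Watrous
method of amplifying a verifier and replacing its witness by the totally mixed
state.
It yields nearly optimal provers that have small total influence as functions
of the oracle.
\end{abstract}

\section{Introduction}

The number of messages is one of the basic resources of an interactive proof
system, and in the classical setting its role is well understood.
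Any constant number of messages can be reduced to two
\cite{Bab85,BM88,GS89}, which gives the class $\mathrm{AM}$, while polynomially
many messages give $\mathrm{IP}=\mathrm{PSPACE}$ \cite{LFKN92,Sha92}.
The first fact holds relative to every oracle.
Aiello, Goldwasser, and H{\aa}stad \cite{AGH90} proved that relativizing methods
cannot extend it: for any unbounded number of messages, there is an oracle
relative to which that many messages are more powerful than two.

Quantum messages change this picture.
Write $\QIP(k)$ for the class of languages with $k$-message quantum interactive
proof systems, and $\QIP$ for the class with polynomially many messages.
Watrous \cite{Wat03} proved $\mathrm{PSPACE}\subseteq\QIP(3)$, and Kitaev and
Watrous \cite{KW00} proved $\QIP=\QIP(3)$.
Marriott and Watrous \cite{MW05} showed that the verifier's one message can be
taken to be uniformly random bits, so that $\QIP$ equals their class
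$\mathrm{QMAM}$.
All of these classes equal $\mathrm{PSPACE}$ \cite{JJUW11}.
Whether three messages can be reduced to two remained open for more than twenty
years \cite{Wat03,JUW09,VW16,KLN19}, until Liu \cite{Liu26} proved
$\QIP(2)=\mathrm{PSPACE}$.

The two parallelization theorems are different in kind.
Kitaev and Watrous transform a given protocol, using its verifier as a black
box, and their result holds relative to every oracle.
Liu's theorem discards the given protocol, passes through
$\QIP\subseteq\mathrm{PSPACE}$, and builds a new protocol from the sum-check
polynomials of a quantified Boolean formula.
This leaves open the black-box form of the question: can an arbitrary protocol
be transformed directly into one with two messages?

To our knowledge, no oracle, classical or quantum, was previously known to
separate $\QIP(2)$ from $\QIP(3)$.
Hybrid arguments in the style of \cite{FS88,BBBV97} cannot give one, as they
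are insensitive to the number of messages.
Lower bounds for weaker proof systems often go through a containment such as
$\mathrm{AM}\subseteq\mathrm{PH}$ or $\mathrm{QMA}\subseteq\mathrm{PP}$, and
Liu's theorem makes a containment of this sort implausible for $\QIP(2)$.
The recent oracles for which $\mathrm{BQP}\not\subseteq\mathrm{IP}$
\cite{BHN26}, or for which $\mathrm{QMA}$ has no interactive proofs with
classical messages \cite{Cak26}, bound the power of classical communication
and do not apply.

This paper answers the question in the negative.
We construct a classical oracle relative to which
$\mathrm{IP}\not\subseteq\QIP(2)$, and therefore $\QIP(2)\neq\QIP(3)$.
The classical protocol in the separation has public coins, has perfect
completeness, makes one query, and may have any unbounded number of messages.
The theorem of \cite{AGH90} stated above thus remains true when the two-message
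proof system is allowed to be fully quantum.

The separation follows from a quantitative bound.
For all positive integers $h$ and $t$ we define a classical game with $2h+1$
messages of $O(ht)$ bits each.
We prove that a two-message quantum proof system for this game, with $q$
queries, an $m$-qubit answer, and a constant gap between completeness and
soundness, must satisfy
\[
m\,q^2=\Omega\big((t+1)^h\big).
\]
No restriction is placed on the verifier's running time, its memory, or the
length of its question.
The bound is nearly met by having the prover write down his entire strategy.

One step of the proof resembles an idea of Marriott and Watrous \cite{MW05}.
They showed that a $\mathrm{QMA}$ verifier can be amplified without lengthening
its $m$-qubit witness.
The factor $2^m$ that is lost by replacing the witness with the totally mixed
state then becomes affordable.
This is how they proved $\mathrm{QMA}\subseteq\mathrm{PP}$, and it is a standard
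first step in $\mathrm{QMA}$ lower bounds (see \cite{BGH26} for a recent
example).
With two messages the totally mixed state is not available, because the prover
cannot alter the reduced state of the verifier's private register.
We take a Gibbs state of the verifier's acceptance operator, and then
pass to the nearest state, in relative entropy, that has the correct reduced
state.
Trading inverse temperature against $m$ shows that this state is nearly optimal for
the prover.
We prove that its total influence as a function of the oracle is $O(mq^2)$.

As in \cite{AGH90}, the separating problem concerns the value of a game tree.
In our game Merlin must finish by naming a secret label of the leaf that was
reached.
Small influence allows an honest quantum prover's state to be broken into
pieces, each depending on the labels of a small set of leaves.
We construct a random game of low value in which every small set of leaves
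consists entirely of winning leaves with positive probability.
A dishonest prover collects the pieces whose leaves are all winning, reweights
them, and mixes them over all honest strategies.
A second moment calculation shows that the mixture has nearly the correct
reduced state, so that he can in fact prepare it.
This step fails for three messages, as it must, because there the verifier's
reduced state depends on the prover's first message.

\subsection*{Organization of the paper}

Section~\ref{sec:background} fixes the model and collects standard facts.
Section~\ref{sec:game} defines the game and describes the effect of quantum
queries on its labels.
Section~\ref{sec:influence} constructs provers of small influence.
Section~\ref{sec:lower} proves the lower bound and derives the oracle
separations from it, and Section~\ref{sec:open} lists some open problems.

\section{Background Information}
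\label{sec:background}

We write $[N]=\{1,\ldots,N\}$.
The class $\mathit{poly}$ consists of the polynomially bounded functions from
$\mathbb{N}$ to the positive integers that are computable in unary in polynomial
time.
The operator, trace, and Frobenius norms are $\|\cdot\|$, $\|\cdot\|_1$, and
$\|\cdot\|_2$.
The von Neumann entropy $S$ and the relative entropy $D(\cdot\|\cdot)$ use
natural logarithms.
Facts about quantum information that are used without a reference can be found
in \cite{Wat18}.

\subsection*{Two-message proof systems with oracles}

An oracle is a set $O$ of strings.
A query gate flips a target qubit when the string in its input register belongs
to $O$.
With or without a control qubit, such a gate has the form
\begin{equation}\label{eq:gate}
I-2\sum_{y\in O}P_y
\end{equation}
for mutually orthogonal projections $P_y$ that do not depend on $O$.

A \emph{two-message verifier} consists of circuits $V_1^O$ and $V_2^O$, built
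from query gates and arbitrary unitary gates that do not depend on $O$.
The verifier applies $V_1^O$ to the all-zero state, keeps a register
$\mathsf{V}$, and sends the remaining qubits to the prover.
The prover, who knows $O$, returns an $m$-qubit register $\mathsf{M}$.
The verifier applies $V_2^O$ to $(\mathsf{V},\mathsf{M})$ together with some
fresh work qubits, and accepts if a measurement of the first qubit gives~1.
We let $q$ bound the total number of query gates, and assume $m,q\geq 1$.
All registers are finite, but only the size of $\mathsf{M}$ will matter.

Let $\sigma^O$ be the reduced state of $\mathsf{V}$ after $V_1^O$ is applied.
With $\Pi_1$ the projection for acceptance, let
\[
Q^O=\big(I\otimes\bra{0\cdots0}\big)\,(V_2^O)^{\dagger}\,\Pi_1\,V_2^O\,
\big(I\otimes\ket{0\cdots0}\big),
\]
which is an operator on $(\mathsf{V},\mathsf{M})$ satisfying $0\leq Q^O\leq I$.
For a state $\rho$ of $\mathsf{V}$, let $\mathcal{S}(\rho)$ be the set of states
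of $(\mathsf{V},\mathsf{M})$ whose reduced state on $\mathsf{V}$ is $\rho$.
By the unitary equivalence of purifications, the prover can produce exactly the
states in $\mathcal{S}(\sigma^O)$.
Throughout the paper $\sigma$ denotes $\sigma^{\varnothing}$, the reduced state
for the empty oracle, and we define
\[
\omega(O)=\max_{\tau\in\mathcal{S}(\sigma^O)}\tr(Q^O\tau),\qquad
\omega_0(O)=\max_{\tau\in\mathcal{S}(\sigma)}\tr(Q^O\tau).
\]
Thus $\omega(O)$ is the maximum acceptance probability, and $\omega_0(O)$ is the
same quantity when $V_1^O$ is replaced by $V_1^{\varnothing}$.
For any fixed prover, this replacement changes the acceptance probability by at
most the distance between the two initial states.
Hence
\begin{equation}\label{eq:first}
|\omega(O)-\omega_0(O)|\leq
\big\|V_1^O\ket{0\cdots0}-V_1^{\varnothing}\ket{0\cdots0}\big\|.
\end{equation}

A language is in $\QIP(2)^O$ if there is a polynomial-time generated family of
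such verifiers for which $\omega(O)\geq 2/3$ on inputs in the language and
$\omega(O)\leq 1/3$ on all other inputs.
Other relativized classes are defined in the same way.

\subsection*{Reduced states}

Let $\mathsf{P}$ be a register of the same size as $(\mathsf{V},\mathsf{M})$.
For a vector $\phi$ of $(\mathsf{V},\mathsf{M},\mathsf{P})$, not necessarily
normalized, we write
\[
[\phi]=\tr_{\mathsf{M},\mathsf{P}}\ket{\phi}\bra{\phi}.
\]
The first lemma says that a small error in the reduced state can be repaired.

\begin{lemma}\label{lem:repair}
Let $\hat\tau$ be a positive semidefinite operator on $(\mathsf{V},\mathsf{M})$,
let $\mu=\tr_{\mathsf{M}}\hat\tau$, and let $\Delta=\|\mu-\sigma\|_1$.
Then $\omega_0(O)\geq\tr(Q^O\hat\tau)-2\sqrt{\Delta}-\Delta$ for every oracle
$O$.
\end{lemma}

\begin{proof}
Let $\phi$ purify $\hat\tau$.
We may write $\phi=(\sqrt{\mu}\otimes U)\sum_i\ket{i}\ket{i}$, where $U$ is an
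isometry from a copy of $\mathsf{V}$ into $(\mathsf{M},\mathsf{P})$.
The unit vector $\phi'=(\sqrt{\sigma}\otimes U)\sum_i\ket{i}\ket{i}$ has
$[\phi']=\sigma$.
By the Powers-St{\o}rmer inequality,
$\|\phi-\phi'\|=\|\sqrt{\mu}-\sqrt{\sigma}\|_2\leq\sqrt{\Delta}$.
The expectations of $Q^O$ in $\phi$ and $\phi'$ therefore differ by at most
$\|\phi-\phi'\|(\|\phi\|+\|\phi'\|)\leq\sqrt{\Delta}(2+\sqrt{\Delta})$.
\end{proof}

To estimate $\Delta$ we use a weighted inner product, as in \cite{Ren05}.
For Hermitian operators $X$ and $Y$ supported on the support of $\sigma$, let
\[
\langle X,Y\rangle_\sigma=\tr\big(\sigma^{-1/2}X\sigma^{-1/2}Y\big),
\]
with inverses taken on the support.
This is nonnegative when $X,Y\geq0$, and $\langle X,\sigma\rangle_\sigma=\tr X$.
H\"older's inequality gives
$\|X\|_1\leq\|\sigma^{-1/4}X\sigma^{-1/4}\|_2$, and taking $X=\mu-\sigma$ we
obtain
\begin{equation}\label{eq:chi}
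\|\mu-\sigma\|_1^2\leq\langle\mu,\mu\rangle_\sigma-2\tr\mu+1.
\end{equation}

\subsection*{Functions of independent variables}

We use the Efron-Stein decomposition \cite[Chapter 8]{OD14}.
Let $\mathcal{X}$ be a finite set, and let $\lambda$ be uniformly distributed on
$[B]^{\mathcal{X}}$.
Functions from $[B]^{\mathcal{X}}$ to a finite-dimensional Hilbert space form a
Hilbert space under the inner product
$\langle\psi,\phi\rangle=\E_\lambda\langle\psi(\lambda),\phi(\lambda)\rangle$.
For $x\in\mathcal{X}$, let $E_x$ be the operator that averages over the
coordinate $\lambda_x$, and let $D_x=I-E_x$.
These operators are commuting orthogonal projections.
For $T\subseteq\mathcal{X}$ define
\[
\psi_T=\prod_{x\in T}D_x\prod_{x\notin T}E_x\,\psi,
\]
and let $\mathcal{H}_T$ be the space of all functions of this form.
The spaces $\mathcal{H}_T$ are mutually orthogonal, and $\psi=\sum_T\psi_T$.
The function $\psi_T$ depends only on the coordinates in $T$, and its average
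over any one of them is zero.
If $\psi$ depends only on the coordinates in $L$, then $\psi_T=0$ unless
$T\subseteq L$.
The \emph{total influence} of $\psi$ is
\[
\sum_{x}\|D_x\psi\|^2=\sum_T|T|\,\|\psi_T\|^2 .
\]

\section{The Game}
\label{sec:game}

Fix positive integers $h$ and $t$.
Let $A$ be the power of two with $4ht\leq A<8ht$, and let
\[
B=2^{5A},\qquad W=(t+1)^h.
\]
Both $h$ and $W$ are at most $2^{A/4}$, so
\begin{equation}\label{eq:params}
h\,W^2\,10^A\leq B.
\end{equation}

The set of \emph{leaves} is $\mathcal{X}=([B]\times[A])^h$, and an oracle for the
game is a set $O\subseteq\mathcal{X}\times[B]$.
The game is played as follows.
\begin{enumerate}
\item For $i=1,\ldots,h$, Merlin sends $y_i\in[B]$ and Arthur replies with a
uniformly random $r_i\in[A]$.
\item Merlin sends $z\in[B]$.
\item Arthur accepts if $(x,z)\in O$, where $x=(y_1,r_1,\ldots,y_h,r_h)$.
\end{enumerate}
There are $2h+1$ messages, each of at most $5A$ bits, and one classical query.

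\begin{definition}
An oracle $O$ is a \emph{positive instance} if Merlin can make Arthur accept with
certainty.
It is a \emph{negative instance} if Merlin cannot make Arthur accept with
probability greater than $1/4$.
\end{definition}

\subsection*{Two families of instances}

A \emph{Merlin node} is a sequence $(y_1,r_1,\ldots,y_i,r_i)$ with $0\leq i<h$.
An \emph{Arthur node} is a sequence $(y_1,r_1,\ldots,r_{i-1},y_i)$ with
$1\leq i\leq h$.
For a set $T$ of leaves, $J(T)$ denotes the set of Arthur nodes that are prefixes
of leaves in $T$, so that $|J(T)|\leq h|T|$.
A \emph{labeling} is an element $\lambda\in[B]^{\mathcal{X}}$.
For a set $L$ of leaves and a labeling $\lambda$, let
\[
O(L,\lambda)=\{(x,\lambda_x)\,:\,x\in L\}.
\]

A \emph{strategy} $s$ assigns a move in $[B]$ to each Merlin node.
Let $L(s)$ be the set of leaves that can be reached when Merlin follows $s$.
A \emph{marking} $G$ assigns a $t$-element set $G_u\subseteq[A]$ to each Arthur
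node $u$.
Let $L(G)$ be the set of leaves that have a prefix $(u,r)$ with $r\in G_u$.
In words, once Arthur makes a marked move, every continuation is winning for
Merlin.
Whenever $s$, $G$, and $\lambda$ are random, they are uniform and independent.

\begin{prop}\label{prop:instances}
For all $s$, $G$, and $\lambda$, the oracle $O(L(s),\lambda)$ is a positive
instance and the oracle $O(L(G),\lambda)$ is a negative instance.
\end{prop}

\begin{proof}
In the first case Merlin follows $s$ and then sends $\lambda_x$.
In the second case each of Arthur's moves is marked with probability $t/A$,
whatever Merlin does.
The game therefore ends in $L(G)$ with probability at most $ht/A\leq1/4$.
\end{proof}

Two combinatorial facts will be needed.
The first is that a random strategy is unlikely to reach any given collection of
nodes.
The second is that a small set of leaves can be placed inside $L(G)$ by a
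suitable marking.

\begin{lemma}\label{lem:spread}
For every set $J$ of Arthur nodes,
$\Pr_s[J\subseteq J(L(s))]\leq B^{-|J|}$.
\end{lemma}

\begin{proof}
An Arthur node $(v,y)$ can belong to $J(L(s))$ only if $s(v)=y$.
If two nodes of $J$ have the same parent $v$, the event is impossible.
Otherwise it imposes $|J|$ independent conditions, each of probability $1/B$.
\end{proof}

\begin{lemma}\label{lem:cover}
Let $T$ be a set of fewer than $W$ leaves.
There are $t$-element sets $g_{T,u}\subseteq[A]$, for $u\in J(T)$, such that
$T\subseteq L(G)$ whenever $G_u=g_{T,u}$ for all $u\in J(T)$.
\end{lemma}

\begin{proof}
Let $g_{T,u}$ consist of the $t$ moves at $u$ that have the most leaves of $T$
below them, with ties broken arbitrarily.
Any other move has at most a $1/(t+1)$ fraction of the leaves of $T$ that lie
below $u$.
If the path to some $x\in T$ avoided the chosen moves in all $h$ rounds, we would
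have $1\leq|T|/(t+1)^h$, contrary to assumption.
\end{proof}

\subsection*{Queries to labeled leaves}

Fix a two-message verifier for oracles $O\subseteq\mathcal{X}\times[B]$, and let
\[
\delta=4q/\sqrt{B}.
\]
For a set $L$ of leaves, let $Q_L$ be the operator that acts on functions from
labelings to vectors of $(\mathsf{V},\mathsf{M},\mathsf{P})$ by
\[
(Q_L\psi)(\lambda)=\big(Q^{O(L,\lambda)}\otimes I\big)\,\psi(\lambda).
\]
The next lemma says that the verifier cannot use a leaf unless its state already
depends on that leaf's label.
It is a simple instance of Zhandry's compressed oracle technique \cite{Zha19}.

\begin{lemma}\label{lem:queries}
There are operators $0\leq\tilde Q_L\leq I$, one for each set $L$ of leaves, for
which the following hold.
\begin{enumerate}
\item $\|Q_L-\tilde Q_L\|\leq\delta$.
\item For every $T$, the operator $\tilde Q_L$ maps $\mathcal{H}_T$ into itself
and agrees there with $\tilde Q_{L\cap T}$.
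\end{enumerate}
Moreover, $\E_\lambda|\omega(O(L,\lambda))-\omega_0(O(L,\lambda))|\leq\delta/2$
for every $L$.
\end{lemma}

\begin{proof}
A space of vector-valued functions of $\lambda$ is the tensor product of the
space of values with one $B$-dimensional factor for each leaf.
By \eqref{eq:gate}, a query gate for $O(L,\lambda)$ acts on it as
\[
I-2\sum_{x\in L}\sum_{z\in[B]}P_{(x,z)}\otimes F_{x,z},
\]
where $F_{x,z}$ is multiplication by the indicator of $\lambda_x=z$.
On the factor for $x$, the operators $F_{x,z}$ and $E_x$ are the projections onto
unit vectors $e_z$ and $e$ whose inner product is $B^{-1/2}$.
Let $\tilde F_{x,z}$ be the projection, on the same factor, onto the line spanned
by $D_xe_z$.
The sine of the angle between this line and $e_z$ is $B^{-1/2}$, so
\[
\|F_{x,z}-\tilde F_{x,z}\|=B^{-1/2},\qquad
\tilde F_{x,z}E_x=E_x\tilde F_{x,z}=0.
\]

Replace $F_{x,z}$ by $\tilde F_{x,z}$ in every query gate.
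As the projections $P_{(x,z)}$ are mutually orthogonal, each modified gate is
unitary and lies within $2B^{-1/2}$ of the original.
Each of the circuits $V_1$ and $V_2$ thus changes by at most $\delta/2$.
Define $\tilde Q_L$ from the modified $V_2$ in the way that $Q_L$ is defined from
$V_2$.
Item~1 follows.
Every gate of the modified circuits commutes with every $E_x$, and so preserves
each $\mathcal{H}_T$.
On $\mathcal{H}_T$ the terms with $x\notin T$ vanish, which gives item~2.

Finally, the constant function with value $\ket{0\cdots0}$ lies in
$\mathcal{H}_\varnothing$, where the modified $V_1$ acts as $V_1^\varnothing$.
Hence
\[
\E_\lambda\big\|V_1^{O(L,\lambda)}\ket{0\cdots0}
-V_1^\varnothing\ket{0\cdots0}\big\|^2\leq(\delta/2)^2,
\]
and the last claim follows from \eqref{eq:first} and Jensen's inequality.
\end{proof}

\section{Provers of Small Influence}
\label{sec:influence}

An optimal prover may depend on the oracle in an arbitrary way, and
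Lemma~\ref{lem:queries} says nothing useful about a prover whose state depends on
all of the labels at once.
This section shows that such dependence can be avoided.

We begin with a comparison.
The procedure of Marriott and Watrous \cite{MW05} alternately measures the
verifier's output qubit and its work qubits.
If the verifier has acceptance operator $Q$, then $Q^N$ is the measurement
operator for the event that the first $N$ outcomes are all~1.
If $N$ is drawn from the Poisson distribution with mean $\beta$, this operator
becomes $e^{-\beta(I-Q)}$.
Weighting the totally mixed state by this test gives
\[
\xi=\frac{e^{\beta Q}}{\tr e^{\beta Q}}.
\]
Amplification does not change the size $m$ of the witness, so in the one-message
case $\xi$ is a nearly optimal witness once $\beta$ is large compared with $m$.
In the two-message case we use the state $\tau\in\mathcal{S}(\sigma)$ that
minimizes $D(\tau\|\xi)$, or equivalently that maximizes
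$\beta\tr(Q\tau)+S(\tau)$.

Entropic regularization also underlies the simulations in \cite{JUW09,JJUW11} and
the low-degree approximation of high-entropy states in \cite{LRS15}.
The exchange argument in the following proof is familiar from the study of stable
learning algorithms \cite{BE02}, and the use of Markov's inequality comes from
the polynomial method \cite{BBC01}.

\begin{theorem}\label{thm:influence}
Fix a two-message verifier with $q$ queries and an $m$-qubit answer, a set $L$ of
leaves, and $\varepsilon>0$.
There is a function $\psi$ from labelings to unit vectors of
$(\mathsf{V},\mathsf{M},\mathsf{P})$, depending only on the labels of leaves in
$L$, for which the following hold.
\begin{enumerate}
\item $[\psi(\lambda)]=\sigma$ for every $\lambda$.
\item $\langle\psi,Q_L\psi\rangle\geq\E_\lambda\,\omega_0(O(L,\lambda))-\varepsilon$.
\item $\sum_T|T|\,\|\psi_T\|^2\leq 4mq^2/\varepsilon$.
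\end{enumerate}
\end{theorem}

\begin{proof}
Write $Q^\lambda$ for $Q^{O(L,\lambda)}$, let $\beta=2m/\varepsilon$, and define
\[
f_\lambda(\tau)=\beta\tr(Q^\lambda\tau)+S(\tau).
\]
Let $\tau_\lambda$ maximize $f_\lambda$ over the compact convex set
$\mathcal{S}(\sigma)$.
The maximizer is unique because $S$ is strictly concave, and so it depends only
on the labels of leaves in $L$.
Let
\[
\psi(\lambda)=\big(\sqrt{\tau_\lambda}\otimes I\big)\sum_i\ket{i}\ket{i}
\]
be its canonical purification.
Item~1 is immediate.

By subadditivity and the Araki-Lieb inequality, every
$\tau\in\mathcal{S}(\sigma)$ satisfies $|S(\tau)-S(\sigma)|\leq m\ln2\leq m$.
Comparing $\tau_\lambda$ with a state that attains $\omega_0$ gives
\[
\tr(Q^\lambda\tau_\lambda)\geq\omega_0(O(L,\lambda))-2m/\beta,
\]
which proves item~2.

For item~3, we first show that every $\tau\in\mathcal{S}(\sigma)$ satisfies
\begin{equation}\label{eq:strong}
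f_\lambda(\tau_\lambda)-f_\lambda(\tau)\geq
\big\|\sqrt{\tau}-\sqrt{\tau_\lambda}\big\|_2^2 .
\end{equation}
Let $\rho$ and $\rho'$ be states with eigenvalues $p_i$ and $p'_j$ and
corresponding orthonormal eigenvectors $u_i$ and $v_j$.
The inequality $\ln c\geq2(1-c^{-1/2})$ gives
\[
D(\rho\|\rho')=\sum_{i,j}|\langle u_i,v_j\rangle|^2\,p_i\ln\frac{p_i}{p'_j}
\geq 2-2\tr\big(\sqrt{\rho}\sqrt{\rho'}\big)
=\big\|\sqrt{\rho}-\sqrt{\rho'}\big\|_2^2 .
\]
For $0<\theta<1$ let $\rho_\theta=(1-\theta)\tau_\lambda+\theta\tau$, which
belongs to $\mathcal{S}(\sigma)$.
We have the identity
\[
S(\rho_\theta)=(1-\theta)S(\tau_\lambda)+\theta S(\tau)
+(1-\theta)D(\tau_\lambda\|\rho_\theta)+\theta D(\tau\|\rho_\theta),
\]
and therefore
\[
f_\lambda(\tau_\lambda)\geq f_\lambda(\rho_\theta)\geq
(1-\theta)f_\lambda(\tau_\lambda)+\theta f_\lambda(\tau)
+\theta\big\|\sqrt{\tau}-\sqrt{\rho_\theta}\big\|_2^2 .
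\]
Rearranging, dividing by $\theta$, and letting $\theta\rightarrow0$ proves
\eqref{eq:strong}.

Now fix a leaf $x$, and let $\lambda^{(x)}$ be obtained from $\lambda$ by
resampling the label of $x$.
The pair $(\lambda,\lambda^{(x)})$ is exchangeable, so
$\E f_\lambda(\tau_{\lambda^{(x)}})=\E f_{\lambda^{(x)}}(\tau_\lambda)$.
By \eqref{eq:strong},
\begin{equation}\label{eq:swap}
\begin{split}
2\|D_x\psi\|^2=\E\big\|\psi(\lambda)-\psi(\lambda^{(x)})\big\|^2
&\leq\E\big(f_\lambda(\tau_\lambda)-f_\lambda(\tau_{\lambda^{(x)}})\big)\\
&=\E\big(f_\lambda(\tau_\lambda)-f_{\lambda^{(x)}}(\tau_\lambda)\big)
=\beta\,\E\tr\big((Q^\lambda-Q^{\lambda^{(x)}})\tau_\lambda\big).
\end{split}
\end{equation}
The entropy has canceled, and the state in the last expression does not depend on
the new label.

It remains to sum over $x$.
Fix $\lambda$, let $\lambda'$ be obtained by resampling each label independently
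with probability $\theta$, and let
\[
p(\theta)=\E_{\lambda'}\tr\big(Q^{\lambda'}\tau_\lambda\big).
\]
Each entry of a query gate is a sum of functions of single labels.
Each entry of $Q^{\lambda'}$ is therefore a sum of functions of at most $2q$
labels, and $p$ is a polynomial of degree at most $2q$.
It maps $[0,1]$ into $[0,1]$, so Markov's inequality for polynomials gives
$|p'(0)|\leq(2q)^2$.
On the other hand,
\[
-p'(0)=\sum_x\E_{\lambda^{(x)}}
\tr\big((Q^\lambda-Q^{\lambda^{(x)}})\tau_\lambda\big).
\]
Averaging over $\lambda$ and applying \eqref{eq:swap}, we obtain
$\sum_x\|D_x\psi\|^2\leq2\beta q^2=4mq^2/\varepsilon$, as required.
\end{proof}

\section{The Separation}
\label{sec:lower}

\subsection*{A lower bound for two messages}

The reduced state of a single component $\psi_T(\lambda)$ need not resemble
$\sigma$.
The following lemma shows that the components together remain bounded by a
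multiple of $\sigma$, even when a few labels are fixed.

\begin{lemma}\label{lem:condition}
Suppose that $\psi$ depends only on the labels of leaves in $L$, and that
$[\psi(\lambda)]=\sigma$ for all $\lambda$.
For every set $X$ of leaves and every value of $\lambda_X=(\lambda_x)_{x\in X}$,
\[
\sum_T\E\big(\,[\psi_T(\lambda)]\;\big|\;\lambda_X\big)\leq5^{|X\cap L|}\,\sigma .
\]
\end{lemma}

\begin{proof}
No component depends on a label outside $L$, so we may assume $X\subseteq L$.
For $Y\subseteq X$ let
\[
\psi^Y=\prod_{x\in Y}D_x\prod_{x\in X\setminus Y}E_x\,\psi
=\sum_{T\,:\,T\cap X=Y}\psi_T .
\]
Two distinct sets $T$ and $T'$ in this sum differ at a leaf outside $X$.
Averaging over the label of that leaf annihilates
$\ket{\psi_T(\lambda)}\bra{\psi_{T'}(\lambda)}$.
The sum in the statement is thus equal to
$\sum_{Y\subseteq X}\E([\psi^Y(\lambda)]\mid\lambda_X)$.

Expanding the operators $D_x=I-E_x$ expresses $\psi^Y(\lambda)$ as a combination
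$\sum_ic_i\phi_i$ of values $\phi_i$ of $\psi$, with $\sum_i|c_i|\leq2^{|Y|}$.
By the Cauchy-Schwarz inequality,
\[
[\psi^Y(\lambda)]\leq\Big(\sum_i|c_i|\Big)\sum_i|c_i|\,[\phi_i]\leq4^{|Y|}\sigma .
\]
The lemma follows, as $\sum_{Y\subseteq X}4^{|Y|}=5^{|X|}$.
\end{proof}

We can now prove the main result.
The calculation in its third step is related to the second moment proof of the
spread lemma \cite{MNSZ22} and to the convex split lemma \cite{ADJ17}, although
neither result is used.

\begin{theorem}\label{thm:lower}
Let $h$ and $t$ be positive integers, and let $0\leq b<a\leq1$.
Suppose that a two-message verifier with $q$ queries and an $m$-qubit answer
satisfies $\omega(O)\geq a$ for every positive instance $O$ and $\omega(O)\leq b$
for every negative instance $O$.
Then
\[
m\,q^2\geq2^{-20}\,(a-b)^5\,(t+1)^h .
\]
\end{theorem}

\begin{proof}
Let
\[
\varepsilon=\frac{a-b}{2},\qquad\eta=\frac{4mq^2}{\varepsilon W}.
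\]
We will prove that $\eta\geq((a-b)/18)^4$.
This suffices, because $mq^2=\eta(a-b)W/8$ and $8\cdot18^4<2^{20}$.
We may assume $\eta\leq1$.
Note that $2/W\leq\eta$, and that $\delta\leq4q/W\leq\eta$ by \eqref{eq:params}.

\medskip\noindent
\emph{Step 1: the dishonest prover.}
For each strategy $s$, let $\psi^s$ be the function that
Theorem~\ref{thm:influence} provides for $L=L(s)$.
By Proposition~\ref{prop:instances} and the last claim of
Lemma~\ref{lem:queries},
\begin{equation}\label{eq:honest}
\langle\psi^s,Q_{L(s)}\psi^s\rangle\geq a-\varepsilon-\delta/2 .
\end{equation}
Call a set of leaves \emph{small} if it has fewer than $W$ elements.
The bound on the total influence implies
\begin{equation}\label{eq:tail}
\sum_{T\text{ not small}}\|\psi^s_T\|^2\leq\eta .
\end{equation}

Let $R=\binom{A}{t}\leq2^A$.
For each small set $T$, fix sets $g_{T,u}$ as in Lemma~\ref{lem:cover}, and define
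\[
w_T(G)=\begin{cases}
R^{|J(T)|}&\text{if $G_u=g_{T,u}$ for all $u\in J(T)$,}\\
0&\text{otherwise.}
\end{cases}
\]
If $w_T(G)\neq0$ then $T\subseteq L(G)$.
The sets $G_u$ are independent, and each is uniform over $R$ values, so
\begin{equation}\label{eq:weights}
\E_G\,w_T(G)=1,\qquad
\E_G\,w_T(G)\,w_{T'}(G)\leq R^{|J(T)\cap J(T')|}.
\end{equation}
On the negative instance $O(L(G),\lambda)$, the prover aims to produce
\[
\hat\tau=\E_s\sum_{T\text{ small}}w_T(G)\,
\tr_{\mathsf{P}}\ket{\psi^s_T(\lambda)}\bra{\psi^s_T(\lambda)} .
\]
This is a positive semidefinite operator that depends on $G$ and $\lambda$.
Its reduced operator on $\mathsf{V}$ is
\[
\mu=\E_s\sum_{T\text{ small}}w_T(G)\,[\psi^s_T(\lambda)] .
\]
Each $\psi^s_T(\lambda)$ is a linear combination of purifications of $\sigma$, so
all of the operators $[\psi^s_T(\lambda)]$ are supported on the support of
$\sigma$.

\medskip\noindent
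\emph{Step 2: the verifier accepts $\hat\tau$.}
Consider a term of $\hat\tau$ with $w_T(G)\neq0$ and $\psi^s_T\neq0$.
The set $T$ is then contained in both $L(G)$ and $L(s)$.
By Lemma~\ref{lem:queries}, the operators $\tilde Q_{L(G)}$ and $\tilde Q_{L(s)}$
agree on $\mathcal{H}_T$, and so
\[
\langle\psi^s_T,Q_{L(G)}\psi^s_T\rangle\geq
\langle\psi^s_T,\tilde Q_{L(s)}\psi^s_T\rangle-\delta\|\psi^s_T\|^2 .
\]
The right-hand side does not depend on $G$, and $\E_Gw_T(G)=1$.
Therefore
\begin{equation}\label{eq:accept}
\begin{split}
\E_{G,\lambda}\tr\big(Q^{O(L(G),\lambda)}\hat\tau\big)
&\geq\E_s\sum_{T\text{ small}}
\langle\psi^s_T,\tilde Q_{L(s)}\psi^s_T\rangle-\delta\\
&\geq\E_s\langle\psi^s,\tilde Q_{L(s)}\psi^s\rangle-\eta-\delta\\
&\geq a-\varepsilon-\eta-5\delta/2 .
\end{split}
\end{equation}
The second inequality uses \eqref{eq:tail} and the fact that $\tilde Q_{L(s)}$
preserves each $\mathcal{H}_T$.
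The third uses \eqref{eq:honest} and item~1 of Lemma~\ref{lem:queries}.

\medskip\noindent
\emph{Step 3: the reduced operator is close to $\sigma$.}
By \eqref{eq:tail} and \eqref{eq:weights} we have
$\E_{G,\lambda}\tr\mu\geq1-\eta$.
For independent random strategies $s$ and $s'$,
\begin{equation}\label{eq:second}
\E_{G,\lambda}\langle\mu,\mu\rangle_\sigma
=\E_{s,s'}\sum_{T,T'\text{ small}}
\E_G\big(w_T(G)w_{T'}(G)\big)\;
\E_\lambda\big\langle[\psi^s_T(\lambda)],[\psi^{s'}_{T'}(\lambda)]\big\rangle_\sigma ,
\end{equation}
and every term is nonnegative.

Fix $s$, $s'$, and a small set $T$, and let $j=|J(T)\cap J(L(s'))|$.
Only sets $T'\subseteq L(s')$ contribute, and for these
\eqref{eq:weights} gives $\E_G(w_Tw_{T'})\leq2^{Aj}$.
The parent of each leaf in $T\cap L(s')$ is one of the $j$ common Arthur nodes,
so $|T\cap L(s')|\leq Aj$.
The vector $\psi^s_T(\lambda)$ is determined by $\lambda_T$.
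Conditioning on $\lambda_T$ and applying Lemma~\ref{lem:condition} to
$\psi^{s'}$ with $X=T$, we find that
\[
\sum_{T'}\E_\lambda
\big\langle[\psi^s_T(\lambda)],[\psi^{s'}_{T'}(\lambda)]\big\rangle_\sigma
\leq5^{Aj}\,\E_\lambda\big\langle[\psi^s_T(\lambda)],\sigma\big\rangle_\sigma
=5^{Aj}\,\|\psi^s_T\|^2 .
\]
The terms of \eqref{eq:second} for this choice of $s$, $s'$, and $T$ thus sum to
at most $\kappa^j\|\psi^s_T\|^2$, where $\kappa=10^A$.

Next we average over $s'$.
By the binomial theorem and Lemma~\ref{lem:spread},
\[
\E_{s'}\,\kappa^j
=\sum_{J\subseteq J(T)}(\kappa-1)^{|J|}\Pr_{s'}\big[J\subseteq J(L(s'))\big]
\leq\Big(1+\frac{\kappa}{B}\Big)^{hW}\leq e^{1/W}\leq1+\frac{2}{W},
\]
where we have used $|J(T)|\leq hW$ and \eqref{eq:params}.
As $\sum_T\|\psi^s_T\|^2=1$, it follows that
$\E_{G,\lambda}\langle\mu,\mu\rangle_\sigma\leq1+\eta$.
Writing $\Delta=\|\mu-\sigma\|_1$, we conclude from \eqref{eq:chi} that
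\begin{equation}\label{eq:close}
\E_{G,\lambda}\,\Delta^2\leq(1+\eta)-2(1-\eta)+1=3\eta .
\end{equation}

\medskip\noindent
\emph{Step 4: conclusion.}
By \eqref{eq:close} and Jensen's inequality,
\[
\E_{G,\lambda}\big(2\sqrt{\Delta}+\Delta\big)
\leq2(3\eta)^{1/4}+(3\eta)^{1/2}\leq5\eta^{1/4}.
\]
Every oracle $O(L(G),\lambda)$ is a negative instance.
Applying Lemma~\ref{lem:queries}, then Lemma~\ref{lem:repair}, and then
\eqref{eq:accept}, we obtain
\[
\begin{split}
b\geq\E_{G,\lambda}\,\omega(O(L(G),\lambda))
&\geq\E_{G,\lambda}\,\omega_0(O(L(G),\lambda))-\delta/2\\
&\geq a-\varepsilon-\eta-3\delta-5\eta^{1/4}
\;\geq\; a-\varepsilon-9\eta^{1/4}.
\end{split}
\]
Hence $9\eta^{1/4}\geq(a-b)/2$, which is the required bound on $\eta$.
\end{proof}

\begin{remark}
The theorem is close to optimal.
Merlin can send, in a single classical message, all of the reachable moves and
labels of a winning strategy.
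This takes at most $10A^{h+1}\leq10(8ht)^{h+1}$ bits.
Arthur then plays the game against this table and makes one query.
For $2\leq h\leq t$ and a constant gap, the least possible value of $mq^2$ is
therefore $t^{\Theta(h)}$.
In this range the messages of the original game have length polynomial in $t$.
The exponential dependence on the number of rounds in the speedup theorem of
\cite{BM88} thus cannot be avoided by allowing the two remaining messages to be
quantum.
\end{remark}

\subsection*{Oracle separations}

For $k\in\mathit{poly}$, let $\mathrm{AM}[k]$ be the class of languages having
classical Arthur-Merlin games with at most $k(n)$ messages on inputs of
length~$n$.

\begin{theorem}\label{thm:oracle}
For every unbounded function $k\in\mathit{poly}$, there is a classical oracle $O$
such that
\[
\mathrm{AM}[k]^O\not\subseteq\QIP(2)^O .
\]
The separating language is unary, and its Arthur-Merlin game has perfect
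completeness and makes one query.
\end{theorem}

\begin{proof}
Let $h(n)=\lfloor(k(n)-1)/2\rfloor$.
For each $n\geq1$ with $h(n)\geq1$, the oracle will contain a block $O_n$ that is
either a positive or a negative instance of the game with $h=h(n)$ and $t=n$.
The element $(x,z)$ of $O_n$ is encoded as the tuple $(1^n,x,z)$, which has length
at least $n$ and at most polynomial in $n$.
No other strings belong to $O$.
The language is
\[
K=\{1^n\,:\,O_n\text{ is a positive instance}\},
\]
and the game itself shows that $K\in\mathrm{AM}[k]^O$.

Enumerate the polynomial-time generated families of two-message verifiers, each
with a polynomial $p$ bounding its size.
We treat them in turn, fixing finitely many blocks at each stage.
Because $h$ is unbounded, we can choose $n$ such that $O_n$ is not yet fixed and
\[
p(n)^3<2^{-20}\,3^{-5}\,(n+1)^{h(n)} .
\]
Fix to be empty every other block that is not yet fixed and has index at most
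$p(n)$.
(The empty set is a negative instance.)
On input $1^n$, the current verifier is now a two-message verifier for the oracle
$O_n$, with $m,q\leq p(n)$.
By Theorem~\ref{thm:lower}, there is a positive instance on which its maximum
acceptance probability is less than $2/3$, or a negative instance on which it is
greater than $1/3$.
Let $O_n$ be such an instance.
Later stages do not affect the verifier's behavior on $1^n$, so it is not a valid
verifier for $K$.
Taking all blocks that are never fixed to be empty completes the construction.
\end{proof}

The hypothesis on $k$ cannot be weakened.
For bounded $k$ we have $\mathrm{AM}[k]^O\subseteq\mathrm{AM}^O\subseteq\QIP(2)^O$
for every oracle $O$ \cite{Bab85,BM88}.

To compare two messages with three, we use two known transformations.
Kitaev and Watrous \cite{KW00} convert any polynomial-message quantum interactive
proof system with perfect completeness and constant soundness error into a
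three-message one with perfect completeness and exponentially small soundness
error.
Marriott and Watrous \cite{MW05} convert the latter into a three-message quantum
Arthur-Merlin game with the same guarantees.
In both cases the new verifier uses the old one only by running its circuits or
their inverses, possibly under the control of other qubits, and the analysis holds
for arbitrary unitary operators.
Both transformations are therefore valid relative to every oracle.
Applying them to the game for $K$ shows that $K$ belongs to $\mathrm{QMAM}^O$, and
hence to $\QIP(3)^O$.

\begin{cor}
There is a classical oracle $O$ for which $\mathrm{IP}^O\not\subseteq\QIP(2)^O$
and $\mathrm{QMAM}^O\not\subseteq\QIP(2)^O$.
In particular,
\[
\QIP(2)^O\neq\QIP(3)^O\qquad\text{and}\qquad
\mathrm{QAM}^O\neq\mathrm{QMAM}^O .
\]
\end{cor}

\noindent
The equality $\QIP(2)=\QIP$ of \cite{Liu26} therefore has no relativizing proof,
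and three is the least number of messages to which quantum interactive proof
systems can be parallelized in a black-box way.

\section{Open questions}
\label{sec:open}

The following problems are suggested by the proof.

\begin{itemize}
\item
Does a lower bound like Theorem~\ref{thm:lower} hold when the two quantum messages
are preceded by a constant number of classical messages, exchanged with a quantum
verifier having private coins?
The verifier's reduced state would then depend on the oracle through the classical
transcript.

\item
Can the bound $O(mq^2)$ on the total influence in Theorem~\ref{thm:influence} be
improved to $O(mq)$?
This would replace $mq^2$ by $mq$ in Theorem~\ref{thm:lower}.

\item
Our game hides the winning leaves behind secret labels.
Does it remain hard for two-message quantum proof systems when the labels are
removed, so that the verifier can test leaves for membership in $L$ directly?
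\end{itemize}

\end{document}
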